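\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Riem}{\mathrm{Rm}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\tr}{\mathrm{tr}}
\renewcommand{\div}{\mathrm{div}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Infinitely many stable Einstein manifolds]{Infinitely many stable Einstein manifolds in a fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

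\begin{abstract}
We show that the stable shrinking fixed points of the Ricci flow do not fall into finitely many families in a given dimension. In dimension seven, and in every odd dimension from twenty-five onwards, infinitely many homotopy types of closed simply connected manifolds carry a dynamically stable Einstein metric of positive scalar curvature. Allowing a fixed cyclic fundamental group, the same holds in every odd dimension from five onwards. The metrics are Sasaki--Einstein and fibre over K\"ahler--Einstein metrics with a small cone angle along an anticanonical divisor. We determine exactly when such metrics are stable by proving a uniform spectral gap for differential forms as the base collapses.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:1}
\subsection{Main results}
An extension of geometrization to higher dimensions needs a list of model geometries. A natural proposal, which motivates the work of Batat, Hall and Murphy \cite{BHM}, is to use the stable fixed points of the Ricci flow. In positive scalar curvature the hope is that stability reduces the very large supply of Einstein metrics to a short list. Hamilton conjectured that in dimension four only $\mathbb{S}^4$ and $\mathbb{CP}^2$ survive, up to coverings (see \cite{CHI}, \cite{BHM}). For the mean curvature flow of hypersurfaces, Colding and Minicozzi \cite{CM} proved that the round sphere is the only closed stable shrinker in each dimension.

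We prove that for the Ricci flow there is no such list: stability does not even restrict the topology to finitely many types. An Einstein metric is \emph{dynamically stable} if every normalised Ricci flow starting close to it exists for all time and converges, modulo diffeomorphisms, to a nearby Einstein metric.

\begin{theorem}\label{thmA}
Let $d=7$, or let $d\geq 25$ be odd. Then infinitely many pairwise non-homotopy-equivalent closed simply connected $d$-manifolds carry a dynamically stable Einstein metric of positive scalar curvature.
\end{theorem}

Without simple connectivity, lens spaces give infinitely many stable examples for a trivial reason. We therefore count universal covers in the next result.

\begin{theorem}\label{thmB}
Let $d=2^k\ell$, where $k\geq0$ and $\ell\geq5$ is odd. Then there are infinitely many closed, dynamically stable Einstein $d$-manifolds of positive scalar curvature whose universal covers are pairwise non-homotopy-equivalent. If $d$ is odd, they can all be taken to have fundamental group $\Z_{(d+1)/2}$.
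\end{theorem}

Both theorems come from one construction. Let $X$ be a Fano manifold of complex dimension $n\geq2$, and let $s$ be a section of $K_X^{-1}$ cutting out a smooth divisor $D$. Regard $s$ as a function on the complement $K_X^\times$ of the zero section in $K_X$. For an integer $N\geq2$ put
\begin{equation}\label{cone}
\CC_N=\{(v,w)\in K_X^\times\times\C:\ w^N=s(v)\},\qquad M_N=\CC_N/\mathbb{R}_+,
\end{equation}
where $\tau\in\C^*$ acts by $(v,w)\mapsto(\tau^Nv,\tau w)$. For large $N$ the closed $(2n+1)$-manifold $M_N$ carries a Sasaki--Einstein metric, recalled in Section \ref{sec:2}. Its stability is decided by two Hodge numbers of $X$.

\begin{theorem}\label{thmC}
Suppose that $b_2(X)=1$ and, if $n\geq3$, that $h^{n-1,1}(X)=0$. Then for all large $N$ the Sasaki--Einstein metric on $M_N$ is a local maximum of Perelman's $\nu$-entropy and is dynamically stable. If either condition fails, the metric is linearly unstable.
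\end{theorem}

The volume of $M_N$ tends to zero as $N\to\infty$, and this has the following consequence.

\begin{cor}\label{corD}
In the dimensions of Theorem \ref{thmA}, the $\nu$-entropy is unbounded below on the class of closed, simply connected, dynamically stable shrinking Ricci solitons.
\end{cor}

The stable metrics are not claimed to be isolated. Deformations of the pair $(X,D)$ give neutral directions, and we show that every neutral direction is integrable. The even-dimensional examples in Theorem \ref{thmB} are quotients of products. Our results say nothing about dimension four.

\subsection{Relation to other works on stability}
Cao, Hamilton and Ilmanen \cite{CHI} computed the second variation of $\nu$, and Cao and He \cite{CH} studied its sign on symmetric spaces. For the weaker notion of stability given by the Einstein--Hilbert functional, non-symmetric examples were found by Schwahn, Semmelmann and Weingart \cite{SSW} and by Schwahn \cite{Sch}. The stable examples of positive scalar curvature recorded in the survey \cite{SS} are all homogeneous, and finitely many simply connected ones occur in each dimension. Large inhomogeneous classes are known to be unstable. These include low-dimensional warped products \cite{GHP}, \cite{BHM}, and Sasaki--Einstein manifolds with $b_2>0$ or, in dimension seven, $b_3>0$. The last result is due to Semmelmann, Wang and Wang \cite{SWW}. It contains the instability statement of Theorem \ref{thmC} when $b_2(X)>1$ or $n=3$.

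Several established ideas enter the proof. On a Calabi--Yau manifold, symmetric tensors can be converted to differential forms \cite{Koi}, \cite{DWW}. For Calabi--Yau cones and their links, related arguments appear in \cite{GHP}, \cite{EST}, \cite{HS} and \cite{vC}. They reduce stability to a lower bound for eigenvalues of forms on a K\"ahler--Einstein orbifold. The main new step is to prove this bound (Proposition \ref{gap}), although the metrics are not explicit and collapse with unbounded curvature. We rely on the description of the collapse by Biquard and Guenancia \cite{BG}. We combine it with Gromov's use of a bounded primitive of the K\"ahler form \cite{Gro}, and with the reduction to fibrewise harmonic forms familiar from other collapsing problems \cite{Lott}.

\subsection{Conventions}
Laplacians are non-negative, which is opposite to the convention of \cite{BHM}. If $\Ric=\lambda g$, the Einstein operator on symmetric $2$-tensors is
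$$\Delta_Eh=\nabla^*\nabla h-2\Riem(h,\cdot)=\Delta_Lh-2\lambda h.$$
A trace-free, divergence-free tensor is called TT. Tensors may be complex, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ denote the Hermitian $L^2$ product and norm. The index of a Fano manifold is the divisibility of its first Chern class.

\section{Background}\label{sec:2}
\subsection{Linear and dynamical stability}
Let $(M,g)$ be closed with $\Ric=\lambda g$ and $\lambda>0$. Modulo scaling and diffeomorphisms, the second variation of $\nu$ is a positive multiple of $-\langle\Delta_Eh,h\rangle$, where $\div\, h=0$ and $\int_M\tr\,h=0$ \cite{CHI}. The metric is linearly unstable if this is positive for some $h$. Kr\"oncke \cite{Kro} proved that if it is non-positive and its kernel is integrable, then $g$ is a local maximum of $\nu$. He also proved that local maxima are dynamically stable. We use these results in the following form.

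\begin{theorem}[Kr\"oncke \cite{Kro}]\label{Kr}
Suppose that the first non-zero eigenvalue of the Laplacian on functions exceeds $2\lambda$, that $\Delta_E\geq0$ on TT tensors, and that every real TT tensor in $\ker\Delta_E$ is tangent to a smooth curve of Einstein metrics. Then $g$ is a local maximum of $\nu$ and is dynamically stable.
\end{theorem}

Indeed, $\tr\,\Delta_Eh=(\Delta-2\lambda)\tr\,h$, so the first hypothesis reduces matters to TT tensors. It also forces nearby solitons to be Einstein, since a non-constant normalised soliton potential is a $2\lambda$-eigenfunction of the weighted Laplacian.

\subsection{Canonical circle bundles}\label{circle}
We recall some standard facts from \cite{BoG}. Let $(Z,g_Z,\omega)$ be a compact K\"ahler--Einstein orbifold of complex dimension $n\geq 2$ with $\Ric=(2n+2)g_Z$. Suppose that $\CC=K_Z^\times$ is a manifold. The unit circle bundle $M\subset\CC$ has a connection form $\eta$, scaled so that $d\eta=2\omega$, and $g=g_Z+\eta^2$ is Einstein with $\lambda=2n$. The cone metric $dr^2+r^2g$ on $\CC$ is Ricci-flat and K\"ahler, and $\xi=J(r\partial_r)$ is dual to $\eta$. A tensor is \emph{horizontal} if its contractions with $\xi$ and $\partial_r$ vanish.

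A tensor $T$ has \emph{charge} $q$ if $\mathcal{L}_\xi T=iqT$. The differential of the tautological $n$-form on $K_Z$ is a parallel holomorphic volume form
$$\Omega=r^{n+1}\zeta\wedge\Omega_0,\qquad \zeta=dr/r+i\eta,$$
where $\Omega_0$ is a horizontal $(n,0)$-form of charge $n+1$. Since $\Omega$ has weight one for the circle action, the flow of $\xi$ has period $2\pi/(n+1)$. Hence
\begin{equation}\label{charges}
\text{every charge lies in }(n+1)\Z.
\end{equation}

The space $\CC_N$ in \eqref{cone} is smooth because $D$ is. The quotient $Z_N=\CC_N/\C^*$ is the orbifold with underlying space $X$ and isotropy $\Z_N$ along $D$. Pulling back the volume form of $K_X^\times$ and dividing by $w^{N-1}$ gives a nowhere vanishing holomorphic volume form of weight one on $\CC_N$. Thus $\CC_N=K_{Z_N}^\times$, and a K\"ahler--Einstein metric on $Z_N$ gives an Einstein metric on $M_N$. The orbifold $Z_N$ has the Hodge numbers of $X$, and $c_1(Z_N)=c_1(X)/N$. In particular
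\begin{equation}\label{volume}
\vol(M_N)=\frac{c_1(X)^n}{(n+1)^{n+1}N^n}\,\vol(\mathbb{S}^{2n+1}).
\end{equation}

Since $X$ is Fano, the Lefschetz theorem gives
\begin{equation}\label{hp0}
h^{j,0}(D)=h^{j,0}(X)=0\qquad(0<j<n-1).
\end{equation}
Holomorphic vector fields on $Z_N$ are sections of $T_X(-\log D)\cong\Omega_X^{n-1}(\log D)$. By the residue sequence they inject into the kernel of $H^0(\Omega_D^{n-2})\to H^1(\Omega_X^{n-1})$. This kernel vanishes, by \eqref{hp0} if $n\geq3$ and because $[D]\neq0$ if $n=2$. So $Z_N$ has no non-zero holomorphic vector fields.

\subsection{K\"ahler--Einstein metrics with small cone angle}
Give the normal bundle of $D$ a Hermitian metric whose curvature is a Ricci-flat K\"ahler form, and let $t$ be the logarithm of the squared norm. Put $\eps=1/((2n+2)N)$. Let $\theta$ be $\eps$ times the connection form of period $2\pi$, with the sign that makes $\omega_D=d\theta$ positive. The corresponding metric $g_D$ is $\eps$ times a fixed metric. For $t<0$ define $x\in(0,1)$ by
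$$\int_0^x\frac{dy}{\Theta(y)}=-\frac{\eps t}{2},\qquad \Theta(x)=4x^{1-n}(1-x^{n+1}).$$
The Calabi metric
\begin{equation}\label{calabi}
\omega_c=d(x\theta),\qquad g_c=x\,g_D+\Theta^{-1}dx^2+\Theta\,\theta^2
\end{equation}
has $\Ric=(2n+2)g_c$ and cone angle $2\pi/N$ along the zero section $x=1$. The form $dx+i\Theta\theta$ has type $(1,0)$.

For large $N$ there is a K\"ahler--Einstein metric $(g_N,\omega_N)$ on $X$ with the same Einstein constant and with cone angle $2\pi/N$ along $D$. By elliptic regularity it is a smooth orbifold metric on $Z_N$. Biquard and Guenancia construct it by gluing \cite[Theorem B and its proof]{BG}. They identify a neighbourhood of $D$ with a disc bundle $\{t\leq -T\}$, independently of $N$, so that the two complex structures differ by terms exponentially small in $|t|$. They define a potential $\phi_N$ on $X\setminus D$ by interpolating between the potential of $\omega_c$ and $N^{-1-1/n}$ times that of the suitably normalised Tian--Yau metric \cite{TY}. The interpolation takes place where $x$ is a negative power of $N$. They then obtain $\omega_N$ as a perturbation satisfying
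\begin{equation}\label{BGest}
\sup_{X\setminus D}|\omega_N-dd^c\phi_N|_{g_N}\longrightarrow0\qquad(N\to\infty).
\end{equation}

Let $U$ be the closure of the complement of the disc bundle. On $\partial U$ the function $x$ is comparable to $N^{-1/n}$. Sets of the form $\{x\leq\delta\}$ are understood to contain $U$. We need the following consequences of the construction.

\begin{proposition}[Biquard--Guenancia]\label{BGprop}
Fix $\delta\in(0,1/2)$ and let $N\to\infty$. The following hold with constants independent of $N$ and $\delta$.
\begin{enumerate}[\upshape(a)]
\item On $U$ the metric $N^{1+1/n}g_N$ is uniformly equivalent to a fixed metric. Outside $U$ the metric $g_N$ is uniformly equivalent to $g_c$.
\item On $\{x\geq\delta\}$ we have $|g_N-g_c|+|\omega_N-\omega_c|\to0$ uniformly.
\item There are $1$-forms $\vartheta$ on $X\setminus D$, equal to $x\theta$ on $\{x\geq\delta\}$, such that $|d\vartheta-\omega_N|\to0$ uniformly and $|\vartheta|\leq C\delta^{(n+1)/2}$ on $\{x\leq\delta\}$.
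\end{enumerate}
\end{proposition}

Parts (a) and (b) hold for the glued metric by construction, and pass to $g_N$ by \eqref{BGest}. For (c), both model potentials, and their interpolation, have gradient $O(x^{(n+1)/2})$ on $\{x\leq1/2\}\setminus U$. On $U$ the gradient is $O(N^{-(n+1)/2n})$. On $\{\delta/2\leq x\leq\delta\}$ we have $|d^c\phi_N-x\theta|\to0$. So we obtain $\vartheta$ by patching $d^c\phi_N$ to $x\theta$ there with a fixed cut-off function of $x$.

\subsection{A heuristic for stability}
The following picture is not used in the proofs. A deformation of the complex cone of charge $q$ gives an eigenvalue $q(q+2n)$ of $\Delta_E$, so it destabilises when $-2n<q<0$. The cone \eqref{cone} has many deformations of negative charge, obtained by adding $w^j$ to its equation for $j\leq N-2$. Their charges are $-(N-j)(n+1)$, which all lie below this interval. By \eqref{charges} the only possible charge in the interval is $-(n+1)$, and deformations of that charge are counted by the primitive part of $H^{n-1,1}(X)$. The remaining danger is a form which is almost harmonic without representing a cohomology class. This is what must be excluded as $Z_N$ collapses.

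\section{Geometric operators for canonical circle bundles}\label{sec:3}
In this section $Z$, $M$ and $\CC$ are as in Section \ref{circle}, and $Z$ has no non-zero holomorphic vector fields. A tensor $T$ on $\CC$ has \emph{rate} $a\in\C$ if $\nabla_{r\partial_r}T=aT$. We use the identities $\nabla(r\partial_r)=\mathrm{Id}$ and $\nabla\xi=J$, and the fact that the curvature of $\CC$ annihilates $\partial_r$ and $\xi$. Write $\mathcal{E}=(r\partial_r)^{1,0}$, and note that $\div\,\mathcal{E}\neq0$.

\begin{lemma}[Harmonic vector fields]\label{vf}
Let $V\neq0$ be a vector field of type $(1,0)$ on $\CC$ with $\nabla^*\nabla V=0$ and rate $a$, where $-2n-1<\mathrm{Re}\,a\leq1$. Then $a=1$ and $V$ is a constant multiple of $\mathcal{E}$.
\end{lemma}
\begin{proof}
We may assume that $V$ has a definite charge $q$. Then $\nabla_\xi V=ipV$ with $p=q+1$. Let $\nabla'V$ and $\nabla''V$ be the horizontal $(1,0)$ and $(0,1)$ parts of $\nabla V$. Separating variables and integrating over $M$ gives
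$$a(a+2n)\|V\|^2=p^2\|V\|^2+\|\nabla'V\|^2+\|\nabla''V\|^2.$$
Stokes' theorem for the form $g(\nabla V,\overline V)\wedge\eta\wedge\omega^{n-1}$ on $M$ gives
$$\|\nabla'V\|^2-\|\nabla''V\|^2=2np\|V\|^2.$$
There is no curvature term, as the horizontal $\omega$-trace of the curvature is the Ricci curvature of $\CC$. It follows that $a(a+2n)\geq|p|(|p|+2n)$.

By \eqref{charges}, either $p=1$ or $|p|\geq n\geq2$. Hence $(a+n)^2$ is real and at least $(n+1)^2$. The assumption on $a$ forces $a=p=1$ and $\nabla''V=0$. Also $\nabla_{r\partial_r+i\xi}V=(a-p)V=0$. Thus $V$ is holomorphic and $\C^*$-invariant. Its projection to $Z$ vanishes, so $V$ is $\mathcal{E}$ times a holomorphic function on $Z$.
\end{proof}

\begin{lemma}[Functions]\label{fn}
The first non-zero eigenvalue on functions of $M$, and hence of $Z$, exceeds $4(n+1)$.
\end{lemma}
\begin{proof}
Let $f$ be a real eigenfunction with eigenvalue $a(a+2n)$, where $a>0$. Then $r^af$ is harmonic. The $(1,0)$ part of its gradient is non-zero, harmonic and divergence-free, and has rate $a-1$. Lemma \ref{vf} gives $a>2$.
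\end{proof}

Let $h$ be a symmetric tensor on $M$ and let $u=u(r)$ be a non-zero function. The usual formulae for a cone show that $ur^2h$ is TT on $\CC$ exactly when $h$ is TT on $M$. In that case
\begin{equation}\label{conelap}
\Delta_E(ur^2h)=u\,\Delta_Eh-\big(r^2u''+(2n+1)ru'\big)h.
\end{equation}

\begin{lemma}[Reduction to horizontal tensors]\label{hor}
Let $h$ be TT on $M$ with $\Delta_Eh=\kappa h$ and $\kappa\leq0$. Then $h$ is horizontal, and its components of types $(2,0)$, $(1,1)$ and $(0,2)$ are TT and satisfy the same equation.
\end{lemma}
\begin{proof}
Choose $a$ with $a(a+2n)=\kappa$ and $-n\leq\mathrm{Re}\,a\leq0$. By \eqref{conelap}, $H=r^{a+2}h$ has rate $a$ and $\Delta_EH=0$. As $\CC$ is K\"ahler, the same is true of each component $H'$ of pure type, and $H'$ is trace-free. As $\CC$ is Ricci-flat, $\div\,H'$ is harmonic. It has rate $a-1$, so it vanishes by Lemma \ref{vf} and its complex conjugate.

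The $1$-form $\sigma=H'(r\partial_r,\cdot)$ has rate $a+1$ and satisfies
$$\nabla^*\nabla\sigma=(\Delta_EH')(r\partial_r,\cdot)-2\,\div\,H'=0,\qquad \div\,\sigma=\tr\,H'=0.$$
If $H'$ has type $(0,2)$, then $\sigma$ is dual to a vector field of type $(1,0)$. By Lemma \ref{vf} this is a divergence-free multiple of $\mathcal{E}$, so $\sigma=0$. Type $(2,0)$ follows by conjugation. Type $(1,1)$ then follows from $H(r\partial_r,\cdot)=0$. A tensor of pure type which annihilates $\partial_r$ also annihilates $\xi$. Hence $H'=r^{a+2}h'$ with $h'$ horizontal and TT, and \eqref{conelap} gives $\Delta_Eh'=\kappa h'$.
\end{proof}

A horizontal trace-free tensor $h$ of type $(1,1)$ corresponds to the primitive $(1,1)$-form $\beta=h(J\cdot,\cdot)$. One of type $(0,2)$ can be viewed as a $(0,1)$-form $\varphi$ with values in $(1,0)$-vectors. It corresponds to the primitive $(n-1,1)$-form $\psi=\varphi\lrcorner\,\Omega_0$. If $h$ has charge $q$, then $\beta$ has charge $q$ and $\psi$ has charge $q+n+1$. We write $d_H=\partial_H+\bar\partial_H$ for the horizontal part of $d$.

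\begin{lemma}[The stability integral]\label{formulae}
Let $h\neq0$ be horizontal and trace-free of charge $q$, and put $\kappa=\langle\Delta_Eh,h\rangle/\|h\|^2$.
\begin{enumerate}[\upshape(1)]
\item In type $(1,1)$, $h$ is TT if and only if $d^*\beta=0$, and then
$$\kappa=q^2-4(n-1)+\|d_H\beta\|^2/\|\beta\|^2.$$
\item In type $(0,2)$, $h$ is TT if and only if $\partial_H\psi=0$, and then
$$\kappa=q(q+2n)+2\|d_H\psi\|^2/\|\psi\|^2.$$
\end{enumerate}
\end{lemma}
\begin{proof}
On $\CC$, contraction with $J$ or with $\Omega$ is a parallel map from symmetric tensors to forms. It therefore intertwines $\Delta_E$ with the Hodge Laplacian.

In type $(1,1)$, $r^2h$ corresponds to $r^2\beta$, and its divergence corresponds to the codifferential. For a coclosed $2$-form $\beta$ on $M$ we have $\Delta_\CC(r^2\beta)=\Delta_M\beta-4(n-1)\beta$. Since $d\beta=iq\,\eta\wedge\beta+d_H\beta$, this proves (1).

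In type $(0,2)$, let $u(r)$ be real and compactly supported. Up to a constant, $ur^2h$ corresponds to the $(n,1)$-form $\Psi=ur^{n+1}\zeta\wedge\psi$, and its divergence corresponds to $\partial\Psi$. Using $d\zeta=2i\omega$ and $\omega\wedge\psi=0$, we find
$$d\Psi=-r^{n+1}\zeta\wedge\Big(\tfrac12(ru'-qu)\,\bar\zeta\wedge\psi+u\,d_H\psi\Big).$$
So $\partial\Psi=0$ exactly when $\partial_H\psi=0$. The form $\Psi$ is primitive of middle degree, so $*\Psi$ is a multiple of $\Psi$ and $\langle\Delta\Psi,\Psi\rangle=2\|d\Psi\|^2$. By \eqref{conelap} and $|\zeta|^2=2r^{-2}$, this identity reads
$$\|\psi\|^2\!\int\big(r^2u'^2+\kappa u^2\big)r^{2n-1}dr=\int\big((ru'-qu)^2\|\psi\|^2+2u^2\|d_H\psi\|^2\big)r^{2n-1}dr.$$
Integrating the cross term by parts gives (2).
\end{proof}

\begin{definition}
Let $\mu_p(Z)$ be the infimum of $\|d\gamma\|^2/\|\gamma\|^2$ over the non-zero coexact primitive $(p,1)$-forms $\gamma$ on $Z$. If there are none, put $\mu_p(Z)=\infty$.
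\end{definition}

\begin{proposition}\label{criterion}
If $Z$ has a non-zero primitive harmonic form of type $(1,1)$ or $(n-1,1)$, then $M$ is linearly unstable. If it has none, and
\begin{equation}\label{thresholds}
\mu_1(Z)>4(n-1),\qquad\mu_{n-2}(Z)>n^2-1,
\end{equation}
then $M$ satisfies the hypotheses of Theorem \ref{Kr}. The curves of Einstein metrics can be chosen invariant under the circle action.
\end{proposition}
\begin{proof}
By Lemma \ref{formulae}, the two kinds of harmonic form give TT tensors with $\kappa=-4(n-1)$ and $\kappa=1-n^2$ respectively. This proves the first claim.

Now suppose that there are no such forms and that \eqref{thresholds} holds. The condition on functions follows from Lemma \ref{fn}, since $2\lambda=4n$. Let $h$ be a TT eigentensor with eigenvalue $\kappa\leq0$. By Lemma \ref{hor} and conjugation, we may take $h$ horizontal, of charge $q$, and of type $(1,1)$ or $(0,2)$.

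In type $(1,1)$ we must have $q=0$, because $(n+1)^2>4(n-1)$. Then $\beta$ is a coclosed primitive form on $Z$. Its harmonic part vanishes, so it is coexact. Hence $\kappa\geq\mu_1(Z)-4(n-1)>0$, a contradiction.

In type $(0,2)$ we have $q(q+2n)\leq0$, so $q=0$ or $q=-(n+1)$ by \eqref{charges}. Suppose that $q=-(n+1)$. Then $\psi$ is a $\partial$-closed primitive form of middle degree on $Z$, and
$$\langle\Delta\psi,\psi\rangle=2\|d\psi\|^2\leq(n^2-1)\|\psi\|^2.$$
So $\psi$ has a non-zero eigencomponent $\psi'$ with eigenvalue $\mu\leq n^2-1$. It is again primitive and $\partial$-closed, and $\mu>0$ by hypothesis. Since $*\psi'$ is a multiple of $\psi'$, we have $\bar\partial^*\psi'=0$. Thus $\gamma=d^*\psi'=\partial^*\psi'$ is a coexact primitive $(n-2,1)$-form with $\Delta\gamma=\mu\gamma$. It is non-zero because $2\partial\gamma=\mu\psi'$. This contradicts \eqref{thresholds}.

Hence $q=0$, and so $\kappa=0$ and $d_H\psi=0$. We have shown that $\Delta_E\geq0$ on TT tensors. Moreover, each real TT tensor in the kernel is pulled back from $Z$ and has the form $h=\omega(\cdot,I\cdot)$. Here $I$ is a divergence-free, $\bar\partial$-closed infinitesimal deformation of the complex structure.

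We integrate $h$ as in \cite{Koi}. Akizuki--Nakano vanishing on the orbifold gives $H^2(Z,T_Z)=H^2(Z,\Omega^{n-1}_Z\otimes K_Z^{-1})=0$. Kuranishi's construction therefore gives a smooth curve $J_\tau$ of orbifold complex structures with derivative $I$ at $\tau=0$. Let $(2n+2)\omega'_\tau$ be the Ricci form of the fixed volume form $\omega^n$ with respect to $J_\tau$. Then $\omega'_\tau$ is a K\"ahler form for $J_\tau$ in the class $[\omega]$. Its derivative at $\tau=0$ is a constant multiple of $d(\div\,I)=0$. Its Ricci potential, which up to sign is $\log((\omega'_\tau)^n/\omega^n)$, is thus $O(\tau^2)$.

The linearised K\"ahler--Einstein equation for potentials is given by $\Delta-4(n+1)$, which is invertible by Lemma \ref{fn}. The implicit function theorem yields K\"ahler--Einstein forms $\omega_\tau=\omega+O(\tau^2)$ for $J_\tau$ in the class $[\omega]$. Choose connection forms $\eta_\tau=\eta+O(\tau^2)$ on $M$ with $d\eta_\tau=2\omega_\tau$. Then $\omega_\tau(\cdot,J_\tau\cdot)+\eta_\tau^2$ is a curve of invariant Einstein metrics with derivative $h$.
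\end{proof}

\section{The proof of Theorem \ref{thmC}}\label{sec:4}
It remains to establish \eqref{thresholds} for the collapsing orbifolds $Z_N$.

\begin{proposition}\label{gap}
Let $n\geq3$ and $b_2(X)=1$. For $p=1$ and for $p=n-2$,
$$\liminf_{N\to\infty}\mu_p(Z_N)\geq2n(n+1).$$
\end{proposition}
\begin{proof}
Suppose that, along a sequence $N\to\infty$, there are coexact primitive $(p,1)$-forms $\gamma$ on $Z_N$ with $\|\gamma\|=1$ and $\|d\gamma\|\leq A$. We must show that $A^2\geq2n(n+1)$.

Fix $\delta\in(0,1/2)$. Constants $C$ are independent of $N$ and $\delta$, constants $C_\delta$ are independent of $N$, and $o(1)$ refers to $N\to\infty$ with $\delta$ fixed. Choose a smooth function $0\leq\chi(x)\leq1$ with
$$\chi=0\text{ on }\{x\leq\delta^2\},\qquad\chi=1\text{ on }\{x\geq\delta\},\qquad|x\chi'|\leq2/|\log\delta|.$$
Let $\vartheta$ be given by Proposition \ref{BGprop}(c), with $\delta^2$ in place of $\delta$.

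We shall use that $\langle d\beta,\gamma\rangle=0$ whenever $\beta$ is smooth on $X\setminus D$ and $\beta,d\beta\in L^2$. This holds because $\gamma$ is bounded and coclosed, and $D$ can be cut off by functions of arbitrarily small Dirichlet energy.

\smallskip
\emph{Step 1: the form does not concentrate near $U$.} As $\gamma$ is primitive of pure type, the Hodge--Riemann identity gives $|\gamma|^2dV=c\,\gamma\wedge\bar\gamma\wedge\omega_N^{n-p-1}$ for a constant $c$. Since $n-p-1\geq1$, we can replace one factor $\omega_N$ by $d\vartheta$:
$$\int(1-\chi)|\gamma|^2dV=c\int(1-\chi)\,\gamma\wedge\bar\gamma\wedge d\vartheta\wedge\omega_N^{n-p-2}+o(1).$$
On the support of $1-\chi$ we have $|\vartheta|\leq C\delta^{(n+1)/2}$. By \eqref{calabi} we also have $|d\chi||\vartheta|\leq C|x\chi'|$. Integration by parts gives
\begin{equation}\label{step1}
1\leq\langle\chi\gamma,\gamma\rangle+C/|\log\delta|+o(1).
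\end{equation}

\smallskip
\emph{Step 2: projection to fibrewise harmonic forms.} The form $\alpha=\chi\gamma$ satisfies $\|\alpha\|+\|d\alpha\|\leq C_\delta$. It is supported in $\{x\geq\delta^2\}$, where the circle action on the normal bundle preserves $g_c$. The generator $W$ of period $2\pi$ has length $\eps\sqrt\Theta\leq C_\delta/N$. Let $\alpha_0$ be the average of $\alpha$. On forms of average zero, $S_1=\iota_W\mathcal{L}_W^{-1}$ satisfies $dS_1+S_1d=1$ and has operator norm at most $C_\delta/N$.

An invariant form is a combination of $1$, $dx$, $\theta$ and $dx\wedge\theta$, whose coefficients are forms on $D$ depending on $x$. On such forms
\begin{equation}\label{dsplit}
d=d_D+dx\wedge\partial_x+\omega_D\wedge\iota,
\end{equation}
where $\iota$ removes the factor $\theta$. The last term has operator norm at most $C_\delta$. Let $\Pi$ denote averaging followed by harmonic projection of the coefficients. Let $S_2=d_D^*G_D$, where $G_D$ is the Green operator of $g_D$, act on coefficients with the usual signs. Since $g_D$ is $\eps$ times a fixed metric, $\|S_2\|\leq CN^{-1/2}$. The operator $S_2$ anticommutes with $dx\wedge\partial_x$. By \eqref{dsplit}, $dS_2+S_2d$ therefore differs from $1-\Pi$ by an operator of norm $o(1)$.

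Consequently $\alpha-\Pi\alpha-d\big(S_1(\alpha-\alpha_0)+S_2\alpha_0\big)$ tends to zero in $L^2$, and
\begin{equation}\label{step2}
\langle\chi\gamma,\gamma\rangle=\langle\Pi\alpha,\gamma\rangle+o(1).
\end{equation}

\smallskip
\emph{Step 3: only primitive forms on $D$ contribute.} By Proposition \ref{BGprop}(b), a form of bounded $L^2$ norm on $\{x\geq\delta^2\}$ pairs with $\gamma$ to give $o(1)$ if its $(p,1)$ part in the Calabi model vanishes. Write $\HH^{i,j}$ for the harmonic $(i,j)$-forms on $D$. By \eqref{hp0}, the $(p,1)$ part of $\Pi\alpha$ is an orthogonal sum
$$\alpha_1+(dx+i\Theta\theta)\wedge\alpha_2+\alpha_3\,dx\wedge\theta.$$
Here $\alpha_1(x)\in\HH^{p,1}$ and $\alpha_2(x)\in\HH^{p-1,1}$, while $\alpha_3(x)$ is a scalar and occurs only if $p=1$.

The second term is the $(p,1)$ part of
$$2\,dx\wedge\alpha_2=d\Big(2\int_{\delta^2}^x\alpha_2\,dy\Big).$$
The form in brackets is in $L^2$, by Cauchy--Schwarz and the finiteness of $\int_0^1\int_0^x\Theta^{-1}\,dy\,dx$. So the second term contributes $o(1)$ to \eqref{step2}.

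If $p\geq2$, then $\alpha_1$ is primitive on $D$ by \eqref{hp0}. If $p=1$, we combine the non-primitive part of $\alpha_1$ with the third term to obtain
$$f_1(x)\,\omega_c+f_2(x)\,dx\wedge\theta,\qquad\|f_1\|+\|f_2\|\leq C.$$
The term $f_1\omega_c$ contributes $o(1)$, because $\gamma$ is primitive. Put $f_3(x)=-\int_x^1y^{-1}f_2(y)\,dy$, extended as a constant over $\{x\leq\delta^2\}$. Then $\|f_3\|\leq C_\delta$ by Proposition \ref{BGprop}(a). Also $f_3\vartheta\in L^2$, since $|f_3|^2=O(1-x)$ near $D$. We have
$$f_2\,dx\wedge\theta=d(f_3\vartheta)-f_3\,\omega_N-f_3(d\vartheta-\omega_N).$$
The first two terms are orthogonal to $\gamma$, and the last tends to zero in $L^2$.

Let $P\subset\HH^{p,1}$ be the subspace of primitive forms, and let $u(x)\in P$ be the corresponding component of $\Pi\gamma$. We have shown that
\begin{equation}\label{step3}
1\leq|\langle\chi u,\gamma\rangle|+C/|\log\delta|+o(1).
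\end{equation}
If $p=1$ and $n\geq4$, then $b_2(D)=b_2(X)=1$, so $P=0$. In that case \eqref{step3} is impossible for small $\delta$, and no such sequence exists. From now on $p=n-2$.

\smallskip
\emph{Step 4: an inequality on the interval.} Forms in $P$ now have middle degree on $D$, so their $L^2(D)$ norm does not depend on $N$. Put $|\sigma|_P^2=2\pi\eps\|\sigma\|^2_{L^2(D)}$. For a $P$-valued function $\sigma(x)$, the norms with respect to $g_c$ are
\begin{equation}\label{norms}
\begin{gathered}
\|\sigma\|^2=\int|\sigma|_P^2\,dx,\qquad\|dx\wedge\sigma\|^2=\int\Theta|\sigma|_P^2\,dx,\\
\|\theta\wedge\sigma\|^2=\int\Theta^{-1}|\sigma|_P^2\,dx.
\end{gathered}
\end{equation}
By \eqref{dsplit}, $dx\wedge u'$ is the orthogonal projection of $d\gamma$ to the forms $dx\wedge\sigma(x)$. Hence
$$\int_{\delta^2}^1|u|_P^2\,dx\leq1+o(1),\qquad\int_{\delta^2}^1\Theta|u'|_P^2\,dx\leq A^2+o(1).$$
The inequality $1+x+\dots+x^n\geq(n+1)x^{n/2}$ gives
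$$\int_0^1\!\!\int_0^x\frac{dy\,dx}{\Theta(y)}=\frac14\int_0^1\frac{x^{n-1}\,dx}{1+x+\dots+x^n}\leq\frac1{2n(n+1)}.$$
Set $\sigma=u(\delta^2)$. By Cauchy--Schwarz,
$$\int_{\delta^2}^1|u-\sigma|_P^2\,dx\leq\frac{A^2}{2n(n+1)}+o(1).$$
In particular $|\sigma|_P\leq C$ for large $N$, and \eqref{step3} becomes
\begin{equation}\label{step4}
1\leq\frac{A}{\sqrt{2n(n+1)}}+|\langle\chi\sigma,\gamma\rangle|+\frac{C}{|\log\delta|}+o(1).
\end{equation}

\smallskip
\emph{Step 5: the boundary value.} The image of $H^{n-2,1}(X)$ in the cohomology of $D$ lies in $P$ if $n\geq4$, and is spanned by $[\omega_D]$ if $n=3$. So we may write $\sigma=\sigma_1+\sigma_2$ in $P$, where $\sigma_1$ is in the image of $H^{n-1}(X)$ and $\sigma_2$ is orthogonal to that image.

The pull-back of $\sigma_1$ to the disc bundle extends to a closed form $\tilde\sigma_1$ on $X$. Choose the extension linearly in $\sigma_1$ and independently of $N$. By Proposition \ref{BGprop}(a), its squared norm on $U$ is at most
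$$CN^{-1-1/n}\|\sigma_1\|^2_{L^2(D)}\leq CN^{-1/n}|\sigma_1|_P^2.$$
By \eqref{norms}, its squared norm on the rest of $\{x\leq\delta\}$ is at most $C\delta|\sigma_1|_P^2$. Since $\gamma$ is coexact, $\langle\tilde\sigma_1,\gamma\rangle=0$. Therefore
\begin{equation}\label{s1}
|\langle\chi\sigma_1,\gamma\rangle|=|\langle(1-\chi)\tilde\sigma_1,\gamma\rangle|\leq C\delta^{1/2}+o(1).
\end{equation}

Next consider the $n$-form $\Phi=\theta\wedge*_D\bar\sigma_2$ on the punctured disc bundle. It is closed because $\sigma_2$ is primitive. We claim that it extends to a closed form over $U$. By Lefschetz duality, it is enough to check that it pairs trivially on $\partial U$ with $H^{n-1}(U)$. The Gysin map $H^{n-2}(D)\to H^n(X)$ is injective, by the weak and hard Lefschetz theorems. Hence $H^{n-1}(X)\to H^{n-1}(U)$ is onto, and the claim follows from the choice of $\sigma_2$.

Choose the extension of $\Phi/\eps$ linearly in $\bar\sigma_2$ and independently of $N$. The $L^2$ norm of an $n$-form on $U$ is scale invariant, so
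$$\|\Phi\|^2_{L^2(U)}\leq C\eps^2\|\sigma_2\|^2_{L^2(D)}\leq C\eps|\sigma_2|^2_P.$$
On the rest of $\{x\leq\delta^2\}$, \eqref{norms} bounds the squared norm by $C\delta^{2n}|\sigma_2|_P^2$. Stokes' theorem now gives
$$|\sigma_2|_P^2=\Big|\int_{\{x=\delta^2\}}\gamma\wedge\Phi\Big|=\Big|\int_{\{x\leq\delta^2\}}d\gamma\wedge\Phi\Big|\leq C(\delta^n+\eps^{1/2})|\sigma_2|_P.$$
Thus $|\langle\chi\sigma_2,\gamma\rangle|\leq C\delta^n+o(1)$. We insert this and \eqref{s1} into \eqref{step4}. Letting $N\to\infty$ and then $\delta\to0$ gives $A^2\geq2n(n+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
By Section \ref{circle}, Proposition \ref{criterion} applies to $Z_N$. The primitive harmonic $(1,1)$-forms span a space of dimension $b_2(X)-1$. For $n\geq3$ every harmonic $(n-1,1)$-form is primitive, since $h^{n-2,0}(X)=0$. This proves the instability statement, and it remains to check \eqref{thresholds}.

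For $n\geq3$ this follows from Proposition \ref{gap}, since $2n(n+1)$ exceeds both $4(n-1)$ and $n^2-1$. For $n=2$, a coclosed primitive $(1,1)$-form is anti-self-dual and hence harmonic, so $\mu_1=\infty$. Bochner's formula for $1$-forms gives $\mu_0\geq6>3$. Theorem \ref{Kr} completes the proof.
\end{proof}

\section{The proofs of Theorems \ref{thmA} and \ref{thmB}}\label{sec:5}
We first describe the topology of $M_N$. The cohomology computation follows the method used by Koll\'ar \cite{Kol} for Seifert bundles in dimension five.

\begin{lemma}\label{top}
Let $X$ have index $\rho$. Then $\pi_1(M_N)\cong\Z_\rho$. For every sufficiently large prime $N$, the integral cohomology of the universal cover of $M_N$ has an element of order $N$.
\end{lemma}
\begin{proof}
By Nori's theorem \cite{Nori}, the complement of a smooth ample divisor in a simply connected projective manifold of dimension at least two has abelian fundamental group. So $\pi_1(X\setminus D)$ is the cokernel of the intersection map $H_2(X;\Z)\to\Z$ with $D$, which is $\Z_\rho$. The set $\{w\neq0\}\subset\CC_N$ is $(X\setminus D)\times\C^*$. Restoring the connected divisor $\{w=0\}$ kills its meridian $(N,1)\in\Z_\rho\times\Z$. The quotient is $\Z_\rho$.

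Let $N$ be a prime dividing neither $\rho$ nor the order of the torsion of $H^*(X;\Z)$. Let $\pi:M_N\to X$ be the projection and put $\mathcal{R}=R^1\pi_*\Z$. The fibres over $D$ have multiplicity $N$, so there is an exact sequence of sheaves
$$0\to\mathcal{R}\to\Z_X\to(\Z/N)_D\to0.$$
We have $b_{n-1}(D)>b_{n-1}(X)$, by the Lefschetz theorem and because $h^{n-1,0}(D)=1$ while $h^{n-1,0}(X)=0$. Hence $H^n(X,\mathcal{R})$ has an element of order $N$. The Leray spectral sequence gives an exact sequence
$$H^{n-1}(X,\mathcal{R})\to H^{n+1}(X;\Z)\to H^{n+1}(M_N;\Z)\to H^n(X,\mathcal{R})\to H^{n+2}(X;\Z).$$
The last group has no $N$-torsion, so our element lifts to $H^{n+1}(M_N;\Z)$. Rationally, the first map is the product with a non-zero multiple of $c_1(X)$. By the hard Lefschetz theorem its cokernel is finite. So the lift has finite order divisible by $N$. Finally, pull-back to the universal cover is injective on $N$-torsion, by the transfer.
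\end{proof}

The cohomology of a closed manifold has torsion at only finitely many primes. The universal covers of the $M_N$ with $N$ prime therefore represent infinitely many homotopy types.

For Theorem \ref{thmA} we need Fano manifolds of index one satisfying the conditions of Theorem \ref{thmC}. We use varieties of lines on complete intersections, which were studied by Debarre and Manivel \cite{DM}.

\begin{lemma}\label{lines}
For every $n\geq12$ there is a Fano $n$-fold $X$ of index one such that $K_X^{-1}$ is very ample, $b_2(X)=1$ and $h^{n-1,1}(X)=0$.
\end{lemma}
\begin{proof}
Choose degrees $(d_1,\dots,d_c)$ of one of the forms $(3,2,\dots,2)$, $(4,2,\dots,2)$ or $(3,3,2,\dots,2)$, where the twos may be absent, so that
$$n=\sum_i(d_i^2-1)-2.$$
The three forms give $n\in6+3\mathbb{N}_0$, $n\in13+3\mathbb{N}_0$ and $n\in14+3\mathbb{N}_0$, so this is possible. Put $m=1+\sum_i\binom{d_i+1}2\geq7$. On $G=\mathrm{Gr}(2,m)$, let $S$ be the dual tautological bundle and $Q$ the quotient bundle, so that $T_G=S\otimes Q$. The bundle $E=\bigoplus_i\mathrm{Sym}^{d_i}S$ is globally generated, and has rank $e=\sum_i(d_i+1)\leq m-3$ and determinant $\OO(m-1)$. The zero locus $X$ of a general section is smooth of dimension $2(m-2)-e=n$, and $K_X=\OO(-1)|_X$.

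Let $F$ be any bundle associated with $S$ by a representation of $GL_2$. Bott's theorem \cite{Bott} gives
\begin{equation}\label{bott}
\begin{aligned}
H^i(G,F)&=0&&\text{for }1\leq i\leq m-3,\\
H^i(G,F\otimes Q)&=0&&\text{for }1\leq i\leq m-4,\\
H^i(G,F\otimes Q^*)&=0&&\text{for }2\leq i\leq m-3.
\end{aligned}
\end{equation}
Indeed, for a summand of highest weight $(a,b)$, one writes $(a+m-1,b+m-2)$ followed by, respectively,
$$(m-3,\dots,0),\qquad(m-3,\dots,1,-1),\qquad(m-2,m-4,\dots,0).$$
There is no cohomology if an entry repeats. Otherwise the cohomology lies in the degree given by the number of inversions. If $a\leq-3$, that number is at least $2m-6>m$.

For $j\geq e-1$, every weight of $\Lambda^jE^*$ has first entry at most $1-m+\max_id_i\leq-3$. This remains true after tensoring with $E^*$ or with $S^*=S(-1)$. Using this for $j\geq e-1$, and \eqref{bott} for $j\leq e-2$, we obtain
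\begin{align*}
H^{j+2}(G,\Lambda^jE^*\otimes E^*)=H^{j+1}(G,\Lambda^jE^*\otimes T_G(-1))&=0&&(j\geq0),\\
H^{j+1}(G,\Lambda^jE^*\otimes\Omega^1_G)&=0&&(j\geq1).
\end{align*}
Also $H^j(G,\Lambda^jE^*\otimes E(-1))=0$ for all $j$, by \eqref{bott} and because $E(-1)$ has no sections. The Koszul resolution $\Lambda^\bullet E^*\to\OO_X$ now gives
$$H^2(X,E^*)=H^1(X,T_G(-1))=H^0(X,E(-1))=0,\qquad h^1(X,\Omega_G^1)\leq1.$$
Together with \eqref{bott} and $H^0(G,E^*)=0$, it also gives $h^0(\OO_X)=1$. So $X$ is non-empty and connected. The conormal sequence yields $h^{1,1}(X)\leq1$, and hence $b_2(X)=1$. The normal sequence yields $H^1(X,T_X(-1))=0$. Since $T_X(-1)\cong\Omega_X^{n-1}$, we get $h^{n-1,1}(X)=0$.

Finally, $X$ is the variety of lines on a complete intersection of degrees $d_i$ in $\mathbb{CP}^{m-1}$. By \cite[Th\'eor\`eme 2.1]{DM}, such an intersection contains a plane if the numbers $3(m-3)-\sum_i\binom{d_i+2}2$ and $m-5-c$ are non-negative. The first equals $n-4$ and the second is positive. A pencil of lines in a plane is a curve in $X$ of anticanonical degree one, so $X$ has index one.
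\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} and Corollary \ref{corD}]
Write $d=2n+1$. For $n\geq12$ take $X$ from Lemma \ref{lines}. For $n=3$ take the Fano threefold $V_{22}$ of genus twelve. It has index one, very ample anticanonical bundle, $b_2=1$ and $b_3=0$ \cite{IP}. Bertini's theorem provides $D$. By Theorem \ref{thmC}, $M_N$ is dynamically stable for large $N$. By Lemma \ref{top} these manifolds are simply connected and represent infinitely many homotopy types.

For a fixed dimension and Einstein constant, $\nu$ differs from the logarithm of the volume by a constant \cite{CHI}. The corollary therefore follows from \eqref{volume}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Write $\ell=2n+1$. Take $X=\mathbb{CP}^n$, which has index $n+1$, and let $D$ be a smooth hypersurface of degree $n+1$. For $k=0$ the result follows from Theorem \ref{thmC} and Lemma \ref{top}.

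Let $k\geq1$ and put $m=2^k$. Take $N$ to be a large odd prime and write $M=M_N$. The element $-1$ of the circle acts on $M$ as a free isometric involution $\iota$. The map
$$(y_1,\dots,y_m)\longmapsto(y_2,\dots,y_m,\iota y_1)$$
generates a cyclic group $\Gamma$ of isometries of $M^m$ of order $2^{k+1}$. Its only involution is $(\iota,\dots,\iota)$, so $\Gamma$ acts freely. We check the hypotheses of Theorem \ref{Kr} for $M^m/\Gamma$. The bound for functions is inherited from $M$.

On $M$, the operator $\Delta_E$ is positive on the span of the tensors $fg$ and $\nabla^2f$ with $\int f=0$, by Lemma \ref{fn}. It is positive on the non-zero tensors $\mathcal{L}_Yg$ with $\div\,Y=0$, by Bochner's formula. Its non-positive eigenspaces on all symmetric tensors are therefore spanned by $g$ and the TT kernel. On the product, $\Delta_E$ acts on mixed components as the connection Laplacian, which is positive. Separating variables and using Lemma \ref{fn} again, we see that its non-positive eigenspaces are spanned by the pull-backs of $g$ and of the TT kernel from the factors.

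A $\Gamma$-invariant trace-free tensor in this span has the form $h\oplus\dots\oplus h$, with $h$ in the TT kernel on $M$. It has eigenvalue zero. It is tangent to the curve $g_\tau\oplus\dots\oplus g_\tau$, where $g_\tau$ is the circle-invariant curve from Proposition \ref{criterion}. Hence $M^m/\Gamma$ is dynamically stable. The cohomology of its universal cover has $N$-torsion by Lemma \ref{top}, so infinitely many homotopy types occur.
\end{proof}

\end{document}
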